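\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate,fullpage}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\newtheorem{convention}[equation]{Convention}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\bp}{\mathbf p}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}

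\title[Doubling unstable minimal hypersurfaces]{Minimal hypersurfaces in every dimension\\ by doubling unstable minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Sigma$ be a closed embedded two-sided minimal hypersurface in a Riemannian manifold of dimension $n+1\ge3$. Assume that its Jacobi fields, if there are any, come from Killing fields. We prove that $\Sigma$ has embedded minimal doublings in each of its neighborhoods if and only if it is unstable. In that case there is a doubling with exactly $m$ catenoidal bridges for every large $m$. No symmetry is assumed and the Morse index is arbitrary. In particular, for every $n\ge2$ and every large $m$, the round $\Sph^{n+1}$ contains an embedded minimal $\#_{m-1}\Sph^1\times\Sph^{n-1}$ with finite symmetry group and volume less than $2|\Sph^n|$. This answers a question of Yau for spheres of all dimensions. We also double the Clifford hypersurfaces and the spherical self-shrinkers, and we show that the assumption on Jacobi fields cannot be omitted.
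\end{abstract}

\maketitle

\section{Introduction}

\subsection*{The historic framework in high dimensions}

When $n\ge3$, nearly all closed embedded minimal hypersurfaces of $\Sph^{n+1}$ with known topology are obtained by reducing the dimension of the problem. Isoparametric foliations and Hsiang's equivariant method \cite{H83} lead to ordinary differential equations; see \cite{FT} for recent examples. Reductions to two dimensions give infinitely many topological types. Ko \cite{Ko} obtains large first Betti number in ambient dimensions four to seven, Wang \cite{W} obtains Seifert fibered hypersurfaces of $\Sph^4$, and Zhang \cite{Z} obtains products of surfaces with spheres of large dimension. The examples in these three papers have continuous symmetry groups. General min-max theory \cite{Song} needs no symmetry, but does not determine the topology. We paraphrase two problems from 1993.

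\begin{question}[Yau {\cite[Problem 32]{Y}}]\label{Qyau}
How can one construct complete minimal hypersurfaces of finite topology, in Euclidean spaces or in spheres, which have no continuous group of symmetries?
\end{question}

\begin{question}[Hsiang {\cite[Problem 6]{H93}}]\label{Qhsiang}
Does every connected sum of products of spheres occur as an embedded minimal hypersurface of a round sphere?
\end{question}

Kapouleas and Zou \cite{KZ} answered Question \ref{Qyau} for $\Sph^4$. They join two copies of the equator by $j^2$ bridges placed on a square lattice in a Clifford torus, and obtain $\#_{j^2-1}\Sph^1\times\Sph^2$ for large $j$. They also double the spherical shrinker in $\R^4$. Their article announces doublings of $\Sph^1\times\Sph^3\subset\Sph^5$, and doublings by Kapouleas of higher-dimensional equators. We have not seen these constructions.

\subsection*{The historic framework for $n=2$ and minimal surface doublings}

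Doubling by gluing began with Kapouleas and Yang \cite{KY}, and the problem of doubling a general minimal surface is discussed in \cite{K11}. Kapouleas \cite{K17} introduced Linearized Doubling (LD), in which the two sheets are approximated by singular solutions of the Jacobi equation. Kapouleas and McGrath \cite{KM} reduced the doubling of a nondegenerate surface to finding a suitable family of LD solutions.

The closest result to ours is due to Chu and Stern \cite{CS}. They find such families by minimizing a Coulomb-type energy. For a generic metric on a closed three-manifold they double every two-sided embedded minimal surface of index one, along some sequence of genera. They leave open embedded doublings of surfaces of higher index, and the extension to higher dimensions.

\subsection*{Brief discussion of the results and the construction}

Throughout, $n\ge2$ and $\Sigma^n$ is a closed, connected, embedded, two-sided minimal hypersurface of a smooth Riemannian manifold $(N^{n+1},g)$.

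\begin{definition}[cf. {\cite{KM,KZ}}]
A \emph{doubling of $\Sigma$ with $m\ge1$ holes} is a smooth closed embedded hypersurface which is the union of two normal graphs over the complement in $\Sigma$ of $m$ smooth open balls with disjoint closures. The graphs are required to meet exactly over the boundaries of the balls.
\end{definition}

Our only hypothesis is the following, which holds trivially if $\Sigma$ is nondegenerate.
\begin{equation}\label{J}\tag{J}
\text{Every Jacobi field on $\Sigma$ is the normal part of a Killing field defined near $\Sigma$.}
\end{equation}
Theorem \ref{main} states that under \eqref{J} there are minimal doublings arbitrarily close to $\Sigma$ if and only if $\Sigma$ is unstable. In the unstable case it gives a doubling with $m$ holes for \emph{every} large $m$, together with the asymptotic size and distribution of the bridges and an asymptotic formula for the volume. Proposition \ref{counter} shows that \eqref{J} cannot be omitted.

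For the equator this extends the existence theorem of \cite{KZ} from $n=3$ and square numbers of bridges to all $n\ge2$ and all large numbers of bridges. It settles the spherical part of Question \ref{Qyau} (Theorem \ref{spheres}). For $n=2$ it removes the restrictions in \cite{CS} on the index and on the sequence of genera, and replaces genericity by \eqref{J}. We do not treat small $m$ or the Euclidean part of Question \ref{Qyau}. For Question \ref{Qhsiang} we obtain only the connected sums listed in Theorem \ref{spheres}.

\subsection*{Outline of strategy and main ideas}

For each well separated configuration $\bp$ of $m$ points we construct a doubling $M_\bp$ which is minimal up to finitely many Lagrange multipliers. We then maximize its volume over $\bp$. The aim of finding doublings of largest area comes from \cite{CS}, and is related to the eigenvalue optimization in \cite{KKMS}. Three points make the argument work in general.

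First, the sizes of the bridges are not found by minimizing an energy. We determine them from a \emph{positive} solution of a discrete version of $Lu=\Lambda\mu u^{n-1}$, where $L$ is the Jacobi operator and $\mu$ is the distribution of the bridges. Positivity gives embeddedness. It also gives invertibility of the linearized equation, whatever the index of $\Sigma$. The best $\mu$ solves an obstacle problem. For $n\ge3$ the bridges have the critical size familiar from the homogenization of perforated domains \cite{CM}.

Second, the multipliers come from geometric constraints. Hence every critical point of $\bp\mapsto|M_\bp|$ gives a minimal hypersurface, and no nondegeneracy in $\bp$ is needed.

Third, we compute the derivative of $|M_\bp|$ in each point with an error smaller than the force between neighboring bridges. This lets us adapt Lieb's separation argument for Coulomb systems (see \cite[Theorem 4.5]{R}) to show that the maximum is interior.

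The splitting of the nonlinear equation into inner and outer problems is a standard device; see for example \cite{dPKW}.

\subsection*{Organization of the presentation}

Section \ref{Scat} concerns the Euclidean catenoid and Section \ref{SLD} the LD solutions. In Section \ref{Sinit} we define the hypersurfaces and solve the equation near each bridge. In Section \ref{Sglobal} we solve the global equation and study the volume. Section \ref{Smain} contains the main theorem and Section \ref{Sapp} its applications.

\subsection*{General notation and conventions}

We use Fermi coordinates $(x,z)$ about $\Sigma$, so that $g=g_z+dz^2$. We set
\[
V=|A|^2+\operatorname{Ric}(\partial_z,\partial_z),\qquad L=\Delta_\Sigma+V,\qquad Q(v)=\int_\Sigma(|\nabla v|^2-Vv^2).
\]
Thus $\Sigma$ is unstable when $Q$ takes a negative value. We let $k=(k_1,\dots,k_{n_0})$ be an $L^2$-orthonormal basis of $\ker L$, possibly empty. The mean curvature $H$ with respect to a unit normal $\nu$ is signed so that the first variation of volume is $-\int H\langle\dot X,\nu\rangle$. We write $\omega=|\Sph^{n-1}|$ and $\alpha=1/n$. We fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Absolutely continuous measures are identified with their densities.

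\begin{convention}
We first choose $\delta>0$ small depending only on $(\Sigma,N,g)$, then $\kappa>0$ small depending on $\delta$, and then $m$ large. We put
\[
d=m^{-1/n},\qquad \rho=\delta d/100.
\]
Constants in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on $(\Sigma,N,g)$ and $\delta$, but not on $m$ or on the positions of the bridges. The symbol $o(\cdot)$ refers to $m\to\infty$ and is uniform in these positions.
\end{convention}

For functions on $\Sigma$ we use the norms
\[
\|F\|_0=\|F\|_{C^0}+d^\alpha[F]_\alpha,\qquad \|f\|_2=\|f\|_{C^1}+d^\alpha\|f\|_{C^{2,\alpha}}.
\]
Schauder estimates give
\begin{equation}\label{schauder}
\|f\|_2\lesssim\|Lf\|_0+\|f\|_{C^1}.
\end{equation}
For a signed measure $F$ we set $\|F\|_{-1}=\sup\{\int v\,dF:\|v\|_{C^1}\le1\}$.

\section{Catenoidal bridges}\label{Scat}

\subsection*{Catenoids in $\R^{n+1}$}

Let $(y,t)\in\R^n\times\R$ and $\zeta(r)=\int_1^r(\tau^{2n-2}-1)^{-1/2}d\tau$. For $n\ge3$ let $T=\zeta(\infty)$. The catenoid $K_s$ of waist radius $s$ is the boundary of
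\[
\Omega_s=\{|y|>s,\ |t|<s\zeta(|y|/s)\}.
\]
Its normal $\nu$ is chosen to point out of $\Omega_s$. We let $s$ range over a compact interval in $(0,2]$. Then
\begin{equation}\label{catexp}
s\zeta(|y|/s)=O(|y|^{4-3n})+
\begin{cases} sT-s^{n-1}|y|^{2-n}/(n-2),&n\ge3,\\ s\log(2|y|/s),&n=2,\end{cases}
\end{equation}
and this expansion can be differentiated in $y$ and $s$. Horizontal translations give the Jacobi fields
\[
J_a=\langle\partial_{y_a},\nu\rangle=-s^{n-1}y_a|y|^{-n}.
\]

Let $K=\Sph^{n-1}\times\R$, and identify each of its two ends $E^\pm$ with $\{|y|\ge10\}$. The \emph{core} of $K$ is what remains after deleting $\{|y|>20\}$ from both ends. Choose diffeomorphisms $X_s:K\to K_s$ and vector fields $N_s$ along them. We take these smooth in $s$ and equivariant under $O(n)\times\mathbb Z_2$, with $\langle N_s,\nu\rangle>0$ and
\[
X_s(y)=(y,\pm s\zeta(|y|/s)),\qquad N_s=\pm\partial_t\qquad\text{on }E^\pm.
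\]
Let $L_s\phi$ be the linearization at $\phi=0$ of the mean curvature of $X_s+\phi N_s$. It equals the Jacobi operator of $K_s$ applied to $\phi\langle N_s,\nu\rangle$. We also set $\chi_0=1-\chi(|y|/20)$ on the ends and $\chi_0=0$ elsewhere.

\subsection*{Linear theory on the catenoid}

The norm of $C^{j,\alpha}_\sigma(K)$ is the $C^{j,\alpha}$ norm on the core plus $\sup_{r\ge10}r^{-\sigma}\|\phi(r\,\cdot)\|_{C^{j,\alpha}(\{1\le|y|\le2\})}$ on each end. Let
\[
\cX=C^{2,\alpha}_{5/2-n}(K),\qquad \cY=C^{0,\alpha}_{1/2-n}(K).
\]
When $n=2$ we add to the definition of $\cX$ the requirement that the rotational average of $\phi$ vanish to first order at the waist. For large $R$ define the $\R^n$-valued function
\[
Z(y)=\chi(2|y|/R)\,y\,|y|^{-n-4}.
\]
By symmetry $\int_{K_s}Z_bJ_a=-c_s\delta_{ab}$, where $c_s\sim1$ uniformly in $R$.

\begin{lemma}\label{catlin}
The map
\[
(\phi,\lambda)\longmapsto\Big(L_s\phi-\lambda\cdot Z,\ \int_{K_s}Z\phi\langle N_s,\nu\rangle\Big)
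\]
is an isomorphism $\cX\times\R^n\to\cY\times\R^n$. Its inverse and the $s$-derivative of its inverse are bounded uniformly in $s$ and $R$. Moreover $\int_{K_s}J_aL_s\phi=0$ for $\phi\in\cX$.
\end{lemma}

\begin{proof}
We use the standard Fredholm theory on asymptotically Euclidean ends \cite{LM}; see \cite{FP} for the catenoid. For $\sigma\notin\mathbb Z$ the Jacobi operator $C^{2,\alpha}_\sigma\to C^{0,\alpha}_{\sigma-2}$ is Fredholm, and its range is the annihilator of the Jacobi fields which are $O(|y|^{2-n-\sigma})$. We therefore need the Jacobi fields which are $O(|y|^{5/2-n})$ and those which are $O(|y|^{-1/2})$.

Expand in spherical harmonics of degree $j$. For $j=0$ the solutions are spanned by $\langle\partial_t,\nu\rangle$ and $\langle(y,t),\nu\rangle$. The first tends to $\pm1$ on $E^\pm$. The second tends to $sT$ on both ends if $n\ge3$, and grows logarithmically if $n=2$. So no nonzero combination decays at both ends. For $n=2$ the condition at the waist removes exactly these two solutions from the kernel, and does not change the range.

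For $j=1$ the radial solution $|y|^{1-n}$ is positive and decays at both ends. Hence any independent solution grows linearly. For $j\ge2$ a solution of sublinear growth is $O(|y|^{2-n-j})$. Its quotient by $|y|^{1-n}$ tends to zero at both ends and solves an equation with negative zeroth order coefficient, so it vanishes.

Thus the kernel of $L_s$ in $\cX$ is spanned by the $J_a/\langle N_s,\nu\rangle$, and its range is the annihilator of the $J_a$. The lemma follows since $c_s\sim1$, $L_s$ is smooth in $s$, and $Z$ converges in $\cY$ as $R\to\infty$.
\end{proof}

\begin{lemma}\label{catforce}
Let $b^\pm\in\R^n$ and $\psi_1=\pm\chi_0\,b^\pm\cdot y$ on $E^\pm$. Then $L_s\psi_1=O((|b^+|+|b^-|)|y|^{1-2n})$ and
\[
\int_{K_s}J_aL_s\psi_1=-\omega s^{n-1}(b^+-b^-)_a.
\]
\end{lemma}

\begin{proof}
The bound holds because linear functions are harmonic. By Green's formula the end $E^\pm$ contributes the limit of $\oint(J_a\partial_r\psi_1-\psi_1\partial_rJ_a)$. This limit is $\mp ns^{n-1}\int_{\Sph^{n-1}}y_a\,b^\pm\cdot y=\mp\omega s^{n-1}b^\pm_a$.
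\end{proof}

\subsection*{Volume of the catenoid}

Set $A_2=\pi$, and $A_n=(1-\frac2n)\omega T$ for $n\ge3$.

\begin{lemma}\label{catvol}
As $r\to\infty$,
\[
|K_1\cap\{|y|\le r\}|-\tfrac{2\omega}nr^n-\omega r^{n-1}\zeta(r)\zeta'(r)=-A_n+O(r^{2-2n}\log r).
\]
\end{lemma}

\begin{proof}
The divergence theorem for the position field gives
\[
n|K_1\cap\{|y|\le r\}|=2\omega\big(r^n\sqrt{1-r^{2-2n}}+\zeta(r)\big).
\]
So the left side is $-\frac\omega nr^{2-n}-(1-\frac2n)\omega\zeta(r)+O(r^{2-2n}\log r)$. Now use \eqref{catexp}.
\end{proof}

\section{LD solutions}\label{SLD}

In Sections \ref{SLD}--\ref{Sglobal} we assume that $\Sigma$ is unstable.

\subsection*{The equilibrium measure}

Define
\[
\Lambda_*=\sup\{-Q(v):v\in H^1(\Sigma),\ |v|\le1\}>0.
\]

\begin{lemma}\label{obstacle}
The supremum is attained by a function $u_*$ with $0<u_*\le1$, which lies in $W^{2,q}$ for all $q<\infty$. We have $Lu_*=\Lambda_*\mu_*$, where $\mu_*$ is a probability measure with bounded density carried by $\{u_*=1\}$. If $V\ge0$, then $u_*=1$, $\Lambda_*=\int V$ and $\mu_*=V/\Lambda_*$.
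\end{lemma}

\begin{proof}
A maximizer exists by the direct method, and we replace it by its absolute value. It then solves the variational inequality for $-\Delta+1$ with upper obstacle $1$ and bounded right side $(1+V)u_*$. Such solutions lie in $W^{2,q}$ for all $q<\infty$ \cite[Chapter IV]{KS}. Hence $Lu_*=V1_{\{u_*=1\}}\ge0$ almost everywhere. Harnack's inequality gives $u_*>0$, and $\int Lu_*=\int u_*Lu_*=\Lambda_*$. The last assertion is immediate.
\end{proof}

Recall that if $u>0$ and $Lu=qu$ with $q$ bounded, then
\begin{equation}\label{ground}
Q(v)+\int qv^2=\int u^2|\nabla(v/u)|^2\qquad\text{for all }v\in H^1(\Sigma).
\end{equation}

\begin{lemma}\label{compare}
Let $\mu$ be a probability measure with bounded density and let $\Lambda>0$. Suppose that $u>0$ satisfies $Lu=\Lambda\mu u^{n-1}$ and $\int u\,d\mu_*=1$. Then
\[
I:=\Lambda\Big(\int u^n\,d\mu\Big)^{1-2/n}\ge\Lambda_*,
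\]
with equality if and only if $(\mu,u,\Lambda)=(\mu_*,u_*,\Lambda_*)$.
\end{lemma}

\begin{proof}
By \eqref{ground} with $v=u_*$ and H\"older's inequality,
\[
\Lambda_*\le\Lambda\int u^{n-2}u_*^2\,d\mu\le\Lambda\int u^{n-2}\,d\mu\le I.
\]
Equality makes $u_*/u$ constant, so $u=u_*$ by the normalization. Then $\Lambda\mu u_*^{n-1}=\Lambda_*\mu_*$, whence $\mu=\mu_*$ and $\Lambda=\Lambda_*$. The converse is clear.
\end{proof}

\subsection*{Scales and Green's functions}

Given $\Lambda$ with $|\Lambda-\Lambda_*|\le\Lambda_*/100$, define $\eps$ and $\ell$ by
\begin{equation}\label{scales}
\Lambda=\frac{\omega m\eps^{n-2}}\ell,\qquad
\ell=\begin{cases}T,&n\ge3,\\ \log(2\rho/\eps),&n=2.\end{cases}
\end{equation}
Set $h=\eps\ell$ and $R=\rho/\eps$. The bridges will have size about $\eps$ and the sheets will have height about $h$.

For $n\ge3$ we have $\eps\sim d^{n/(n-2)}$ and $R\sim d^{-2/(n-2)}$, and we put $\theta=d^{1+1/n}$. For $n=2$ we have $\ell\sim m$, so $\eps$ is exponentially small in $m$, and we put $\theta=\eps^{1/3}$. Finally let $\eps_0$ be the value of $\eps/\log m$ at $\Lambda=0.99\Lambda_*$. Then $\eps/\eps_0\lesssim\log m$ if $n\ge3$, and $\eps/\eps_0\le\eps^{-1/10}$ if $n=2$. In all dimensions
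\begin{equation}\label{small}
hd^{-\alpha}\log R+hR^{1/2}+R^{2-2n}+m\eps^n+\eps(\eps/\eps_0)^2\lesssim\theta,\qquad \ell^2\theta=o(d).
\end{equation}

For $a\in[\frac23\min u_*,\frac32]$ define $s(a)$ by
\begin{equation}\label{sdef}
s(a)=a\quad(n\ge3),\qquad s(a)\big(1-\ell^{-1}\log s(a)\big)=a\quad(n=2).
\end{equation}
When $n=2$ we take the solution near $a$. Then $s(a)-a=O(1/m)$, together with its derivatives in $a$ and $\Lambda$.

Let $p\in\Sigma$, let $x$ denote normal coordinates at $p$, and let $r=|x|$. Put
\[
\Phi(r)=-\frac{r^{2-n}}{(n-2)\omega}\quad(n\ge3),\qquad \Phi(r)=\frac1{2\pi}\log\frac r\rho\quad(n=2),
\]
and $\Phi_p=\Phi+\Psi_p$ on $B(p,3\rho)$. For $n\ge3$ we take $\Psi_p=0$.

For $n=2$ we choose $\Psi_p$ so that $L\Phi_p=\delta_p$ and $\Psi_p(p)=0$. To do so we solve $L\Psi_p=\delta_p-L\Phi=O(1+|\log(r/\rho)|)$ with zero boundary values, and subtract the solution of the homogeneous equation which has constant boundary values and the same value at $p$. Rescaled $W^{2,q}$ estimates give $|\nabla\Psi_p|\lesssim\rho$. Schauder estimates on annuli then give
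\begin{equation}\label{Psi}
|\nabla^j\Psi_p|\lesssim_j\rho\,r^{1-j}\qquad(j\ge0,\ 0<r\le2\rho).
\end{equation}

In all dimensions define $\eta_p=-[L,\chi(r/\rho)]\Phi_p$. It is supported in $\{\rho/2\le r\le\rho\}$ and is smooth in $p$. Moreover
\begin{equation}\label{eta}
\eta_p=\rho^{-n}\big(\eta(x/\rho)+O(\rho^2)\big),
\end{equation}
with corresponding derivative bounds, where $\eta$ is a fixed smooth radial function with $\int_{\R^n}\eta=1$.

\subsection*{The family of LD solutions}

For a tuple $\bp$ of $m$ or $m-1$ points of $\Sigma$ put
\[
\mu_\bp=\frac1m\sum_i\delta_{p_i},\qquad D(\bp)=\|\mu_\bp-\mu_*\|_{-1}.
\]
We call $\bp$ \emph{admissible} if $\dist(p_i,p_j)>\delta d/4$ for $i\ne j$ and $D(\bp)<2\kappa$. Let $\cU\subset\Sigma^m$ be the open set of admissible $m$-tuples. Define
\[
S(u)=\frac1m\sum_is(u(p_i))^{n-1}\eta_{p_i}.
\]
We will solve
\begin{equation}\label{model}
Lu=\Lambda S(u),\qquad\int u\,d\mu_*=1.
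\end{equation}
Adding $\frac\Lambda m\sum s(u(p_i))^{n-1}\chi(r/\rho)\Phi_{p_i}$ to $u$ gives an LD solution, exactly if $n=2$ and approximately if $n\ge3$. By \eqref{sdef} its heights match those of the catenoids. We work with the smooth part $u$.

\begin{proposition}\label{LD}
There is $\kappa_0\le\frac1{100}\min\{\Lambda_*,\min u_*\}$, depending on $\delta$, such that the following hold for small $\kappa$, large $m$ and admissible $\bp$. Let $\mathbb B$ be the closed ball of radius $\kappa_0$ about $(u_*,\Lambda_*)$ in $C^1\times\R$.
\begin{enumerate}[(i)]
\item Equation \eqref{model} has a unique solution $(u_\bp,\Lambda_\bp)$ in $\mathbb B$. It lies in the concentric ball of half the radius, it is smooth in $\bp$, and $\|u_\bp\|_2\lesssim1$. It tends to $(u_*,\Lambda_*)$ if $m\to\infty$ and $D(\bp)\to0$.
\item If $(u,\Lambda)\in\mathbb B$ with $u$ smooth, then
\[
\|u-u_\bp\|_{C^1}+|\Lambda-\Lambda_\bp|\lesssim\|Lu-\Lambda S(u)\|_{C^0}+\Big|\int u\,d\mu_*-1\Big|.
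\]
\item The operator $P=L-\Lambda_\bp\,\partial_uS(u_\bp)$ is invertible, and $\|P^{-1}F\|_2\lesssim\ell\|F\|_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the operator
\[
P_*(v,\Lambda')=\Big(Lv-(n-1)\Lambda_*\mu_*v-\Lambda'\mu_*,\ \int v\,d\mu_*\Big)
\]
from $W^{2,q}\times\R$ to $L^q\times\R$, where $q>n$. It has index zero. If $P_*(v,\Lambda')=0$, then $Q(v)+(n-1)\Lambda_*\int v^2d\mu_*=0$. Since $n\ge2$, \eqref{ground} with $u=u_*$ shows that $v$ is a multiple of $u_*$. So $v=0$ and $\Lambda'=0$, and $P_*$ is invertible.

For each $\tau>0$ there is $C_\tau$ with
\begin{equation}\label{ehrling}
\|P_*^{-1}(F,0)\|_{C^1\times\R}\le\tau\|F\|_{L^\infty}+C_\tau\|F\|_{-1}.
\end{equation}
Otherwise some sequence bounded in $L^\infty$ and tending weakly to zero would have images of unit norm. This contradicts the compactness of $W^{2,q}\subset C^1$.

By \eqref{eta} and the separation of the points, for $v\in C^1$ we have
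\begin{equation}\label{weak}
\Big\|\frac1m\sum v(p_i)\eta_{p_i}\Big\|_0\lesssim\|v\|_{C^0},\qquad
\Big\|\frac1m\sum v(p_i)\eta_{p_i}-v\mu_*\Big\|_{-1}\lesssim(D(\bp)+d)\|v\|_{C^1}.
\end{equation}
Equation \eqref{model} is the fixed point equation for
\[
\cT(u,\Lambda)=P_*^{-1}\big(\Lambda S(u)-(n-1)\Lambda_*\mu_*u-\Lambda\mu_*,\ 1\big).
\]
Differentiate the first argument of $P_*^{-1}$ at a point of $\mathbb B$ in a unit direction. By \eqref{weak}, and since $u_*=1$ on the support of $\mu_*$, the result is $O(1)$ in $L^\infty$ and $O(\kappa_0+D(\bp)+d)$ in $\|\cdot\|_{-1}$. By \eqref{ehrling}, $\|D\cT\|\le\frac12$ on $\mathbb B$ once $\kappa_0$ and $\kappa$ are small. Similarly
\[
\cT(u_*,\Lambda_*)-(u_*,\Lambda_*)=P_*^{-1}\big(\Lambda_*(S(u_*)-\mu_*),0\big)
\]
tends to zero with $D(\bp)+d$. Its norm is at most $\kappa_0/4$ after decreasing $\kappa$. The contraction principle, \eqref{schauder} and the implicit function theorem give (i) and (ii).

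The bound on $D\cT$ also shows that the linearization of \eqref{model},
\[
(v,\Lambda')\longmapsto\Big(Pv-\Lambda'\big(S(u_\bp)+O(1/m)\big),\ \int v\,d\mu_*\Big),
\]
has a uniformly bounded inverse from $L^\infty\times\R$ to $C^1\times\R$. From \eqref{sdef} we compute
\[
Pu_\bp=-(n-2)\Lambda_\bp S(u_\bp)\quad(n\ge3),\qquad
Pu_\bp=-\ell^{-1}\Lambda_\bp\big(S(u_\bp)+O(1/m)\big)\quad(n=2).
\]
We may therefore replace the coefficient of $\Lambda'$ by $c\,Pu_\bp$, for a constant $c\sim\ell$, and retain a uniformly bounded inverse. This solves $P(v+c\Lambda'u_\bp)=F$ with $\|v\|_{C^1}+|\Lambda'|\lesssim\|F\|_{C^0}$. Since $P$ has index zero, (iii) follows from \eqref{schauder} and \eqref{weak}.
\end{proof}

\begin{lemma}[Adding one point]\label{add}
Suppose that $\bp'$ has $m-1$ points, and that $\bp'$ and $\bp=(\bp',p)$ are admissible. Then
\[
|\Lambda_\bp-\Lambda_{\bp'}|+\|u_\bp-u_{\bp'}\|_{C^0}+|\nabla u_\bp(p)-\nabla u_{\bp'}(p)|\lesssim d^2\log m.
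\]
\end{lemma}

\begin{proof}
Fix $r_0$ less than the injectivity radius of $\Sigma$. Let $\Pi=\chi(r/r_0)(1-\chi(r/\rho))\Phi(r)$, centered at $p$. This function vanishes near $p$. It satisfies $|\nabla\Pi|\lesssim\rho^{1-n}$ and $|\Pi|+|L\Pi-\eta_p|\lesssim\rho^{2-n}\log m$. Put
\[
\tilde u=u_{\bp'}+m^{-1}\Lambda_{\bp'}\,s(u_{\bp'}(p))^{n-1}\Pi.
\]
Then $\tilde u-u_{\bp'}$ is $O(d)$ in $C^1$ and $O(d^2\log m)$ in $C^0$. So $(\tilde u,\Lambda_{\bp'})$ lies in $\mathbb B$ and solves \eqref{model} for $\bp$ up to $O(d^2\log m)$. Apply Proposition \ref{LD}(ii).
\end{proof}

\section{The initial hypersurfaces and the equation on the bridges}\label{Sinit}

Fix $\bp\in\cU$. Take $\Lambda=\Lambda_\bp$, with the corresponding $\eps,\ell,h,R$ and function $s(\cdot)$. We put $t=z/\eps$ and $G=\eps^{-2}g$. Near each $p=p_i$ we use the coordinates $y=x/\eps$, with respect to an orthonormal frame of $T_p\Sigma$. Let $\cH(F)$ be the mean curvature in $G$ of the graph $t=F$, with respect to the upward normal.

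\subsection*{The hypersurfaces}

The \emph{outer data} $\xi=(u,w,\beta)\in C^{2,\alpha}\times C^{2,\alpha}\times\R^{n_0}$ range over the ball
\[
\cB=\{\|u-u_\bp\|_2+\|w\|_2+|\beta|\le d/\ell\}.
\]
We set $f^\pm=w\pm u$. At each $p=p_i$ let $s=s(u(p))$ and
\[
\Gamma=s\zeta(|y|/s)-\ell u(p),\qquad\gamma=\Gamma+\omega s^{n-1}\Psi_p.
\]
By \eqref{catexp}, \eqref{scales} and \eqref{sdef},
\begin{equation}\label{gamma}
\gamma=\frac{\ell\Lambda}m s^{n-1}\Phi_p+O(|y|^{4-3n}).
\end{equation}
Given $\phi\in\cX$ with $\|\phi\|\le R^{-1/2}$, define on the part of $K$ where $|y|\le2R$
\[
X=X_s+\ell w(p)\partial_t+(\psi+\phi)N_s,\qquad
\psi=\chi_0\big(\pm\ell(f^\pm-f^\pm(p))+\omega s^{n-1}\Psi_p\big)\text{ on }E^\pm.
\]
For $|y|\ge20$ this parametrizes the graphs $t=\ell f^\pm\pm(\gamma+\phi)$.

\begin{definition}
Given $\xi\in\cB$ and one such $\phi$ for each $p_i$, let $M$ be the hypersurface which consists of
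\begin{enumerate}[(i)]
\item the image of $X$, where $|y|\le R/2$;
\item the graphs $t=\ell f^\pm\pm\chi(|y|/R)(\gamma+\phi)$, where $R/2\le|y|\le R$;
\item the graphs $t=\ell f^\pm$, outside the balls $B(p_i,\rho)$.
\end{enumerate}
\end{definition}

For $10\le|y|\le R$ we have $h|y|\lesssim d\,\zeta(|y|/s)$. It follows that the two sheets satisfy $\pm t=(1+o(1))s\zeta(|y|/s)$ there. Outside the balls $\pm t\sim\ell$. On each core, $X$ is $C^2$-close to $X_s$. Hence $M$ is embedded and bounds a thin region $\Omega$, and we let $\nu$ point out of $\Omega$. Outside the cores $\pm z>\eps_0$ on the two sheets.

Near a waist $M$ is given by $|y|=r(y/|y|,t)$, where $\partial_t^2r>0$ and $r$ has one minimum in $t$ in each direction. Away from the waists it is transverse to $\partial_t$. So $M$, when smooth, is a doubling with $m$ holes.

\subsection*{The constrained equation}

Fix a smooth odd function $\vartheta$ with $\vartheta=1$ on $[1,\infty)$. Define the ambient functions
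\[
Y=k(x)\,\vartheta(z/\eps_0),\qquad Z_p=\chi(2r/\rho)\,x\,r^{-n-4}=\eps^{-n-3}Z(y).
\]
The closure of $\Omega$ avoids the singular set of $Z_{p_i}$. We will solve
\begin{equation}\label{constrained}
H=h\,\beta\cdot Y+\eps^{n+2}\sum_i\lambda_i\cdot Z_{p_i}\ \text{ on }M,\qquad\int_\Omega Y=0,\qquad\int_\Omega Z_{p_i}=0\ \text{ for all }i.
\end{equation}
It will matter that $Y$ does not depend on $\bp$, and that $Z_{p_i}$ depends only on $p_i$. In the metric $G$ the first equation reads $H_G=\eps h\,\beta\cdot Y+\lambda_i\cdot Z$ near $p_i$. Its residuals on the graphs $t=\ell f^\pm$ are
\[
\cO^\pm=\pm\big(\cH(\ell f^\pm)-\eps h\,\beta\cdot k\big).
\]

\begin{convention}
Pointwise bounds on $K$ include the corresponding scale-invariant H\"older seminorms. Derivatives of functions of $y$ are taken in $y$, except that $\nabla u(p)$ and $\nabla f^\pm(p)$ are gradients on $\Sigma$.
\end{convention}

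\subsection*{Mean curvature on the ends}

The formula for the mean curvature of a graph in Fermi coordinates gives
\begin{equation}\label{graph}
\cH(F)=\eps^2LF+a(\eps y,\eps F,\nabla F)\cdot\nabla^2F+\eps\, b(\eps y,\eps F,\nabla F).
\end{equation}
Here $a(x,z,q)$ and $b(x,z,q)$ are smooth, $a$ is even in $q$, $a(x,0,0)=0$, and $b=O(z^2+|q|^2)$. Since $x$ are normal coordinates, $a(x,0,q)-a(0,0,q)=O(|x|^2|q|^2)$ and $b(0,0,q)$ is even in $q$. The Euclidean mean curvature operator is $\Delta+\cN$, where $\cN(F)=a(0,0,\nabla F)\cdot\nabla^2F$. Also
\begin{equation}\label{LminusD}
\eps^2L-\Delta=O(\eps^2|y|^2)\nabla^2+O(\eps^2|y|)\nabla+O(\eps^2).
\end{equation}

Define $B^\pm$ and $\cD^\pm$ by
\[
B^\pm(\varrho)=\pm\big(\cH(\ell f^\pm\pm\varrho)-\cH(\ell f^\pm)\big)=\eps^2L\varrho+\cN(\varrho)+\cD^\pm(\varrho).
\]
We apply these on $\{20\le|y|\le2R\}$ to $\varrho=\gamma+\phi$ and to $\varrho=\chi(|y|/R)(\gamma+\phi)$. By \eqref{Psi} and \eqref{gamma} both satisfy
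\begin{equation}\label{tail}
|\varrho|\lesssim\ell,\qquad\eps|\varrho|+|\nabla\varrho|+|y||\nabla^2\varrho|\lesssim|y|^{1-n}.
\end{equation}
Let $\psi_1$ be as in Lemma \ref{catforce} with $b^\pm=h\nabla f^\pm(p)$.

\begin{lemma}\label{ends}
For these functions $\varrho$ the following hold.
\begin{enumerate}[(i)]
\item $|\cD^\pm(\varrho)|\lesssim h|y|^{-n}$, and the same bound holds for the derivative in $\xi$. The derivative in $\phi$ has norm $\lesssim h$ with respect to the norms of $\cX$ and $\cY$.
\item $\cD^\pm(\gamma)=\cD_0^\pm+L_s\psi_1+O(h^2d^{-\alpha}|y|^{1-n})$, where $\cD_0^\pm$ is even in $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat the upper end; the lower end follows by reversing $z$. The function $F=\ell f^+$ satisfies
\begin{equation}\label{sheet}
|F|\lesssim\ell,\qquad|\nabla F|\lesssim h,\qquad|\nabla^2F|\lesssim\eps hd^{-\alpha}.
\end{equation}
Write $a[F]=a(\eps y,\eps F,\nabla F)$, and similarly $b[F]$. Then
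\[
\cD^+(\varrho)=\big(a[F+\varrho]-a(0,0,\nabla\varrho)\big)\cdot\nabla^2\varrho+\big(a[F+\varrho]-a[F]\big)\cdot\nabla^2F+\eps\big(b[F+\varrho]-b[F]\big).
\]
By \eqref{tail} and \eqref{sheet} the three terms are bounded, up to constants, by
\[
h|y|^{-n},\qquad\eps hd^{-\alpha}|y|^{1-n},\qquad\eps(h+|y|^{1-n})|y|^{1-n}.
\]
Each is $\lesssim h|y|^{-n}$ because $\eps|y|\lesssim d$. A unit variation of $\xi$ changes $F$ and $\varrho$ by functions which again satisfy \eqref{sheet} and \eqref{tail}. A unit variation of $\phi$ satisfies \eqref{tail} up to a factor $|y|^{1/2}$. Differentiating the three terms therefore gives (i).

For (ii) we expand one order further. With derivatives of $a$ evaluated at $(0,0,\nabla\gamma)$,
\begin{align*}
a[F+\gamma]-a(0,0,\nabla\gamma)&=\eps(F(0)+\gamma)\,\partial_za+\nabla F(0)\cdot\partial_qa+O(h^2d^{-\alpha}|y|),\\
b[F+\gamma]-b[F]&=b(0,0,\nabla\gamma)+O(h|y|^{1-n}).
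\end{align*}
The second term of $\cD^+$ is part of the error. By \eqref{Psi}, replacing $\gamma$ by the radial function $\Gamma$ in the resulting main terms costs $O(h^2|y|^{1-n})$. The terms with $\partial_za$ and $b$ are then even in $y$. The term with $\partial_qa$ is the linearization of $\Delta+\cN$ at $\Gamma$ applied to $\nabla F(0)\cdot y$, which is $L_s\psi_1$.
\end{proof}

\subsection*{The equation on a bridge}

Define $\cR$ and $\cR'$ by
\begin{align*}
H_G(X)-\eps h\,\beta\cdot Y(X)-\lambda\cdot Z(X)-\chi_0\cO^\pm&=L_s\phi-\lambda\cdot Z(X_s)+\cR(\phi,\lambda),\\
\int_\Omega Z\,d\mathrm{vol}_G&=\int_{K_s}Z\phi\langle N_s,\nu\rangle+\cR'(\phi).
\end{align*}
For $|y|\ge20$ the left side of the first line is $B^\pm(\gamma+\phi)-\lambda\cdot Z$. The \emph{inner problem} at $p$ is the system
\begin{equation}\label{inner}
L_s\phi-\lambda\cdot Z(X_s)+\chi(|y|/2R)\,\cR(\phi,\lambda)=0\ \text{ on }K,\qquad\int_\Omega Z\,d\mathrm{vol}_G=0.
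\end{equation}

\begin{proposition}\label{innerprop}
For each $\xi\in\cB$, \eqref{inner} has a unique solution with $\|\phi\|_\cX+|\lambda|\le R^{-1/2}$. The solution is smooth in $\xi$. It and its derivative in $\xi$ have norm $\lesssim h$. Moreover
\begin{equation}\label{force}
\lambda\cdot\int_{K_s}ZJ_a=-2\omega hs^{n-1}\partial_au(p)+o(hd).
\end{equation}
\end{proposition}

\begin{proof}
We first estimate $E=\cR(0,0)$. Since $\Delta\Gamma+\cN(\Gamma)=0$, for $|y|\ge20$ we have
\[
E=e+\cD^\pm(\gamma),\qquad e=(\eps^2L\gamma-\Delta\Gamma)+(\cN(\gamma)-\cN(\Gamma)).
\]
For $n\ge3$, \eqref{LminusD} gives $|e|\lesssim\eps^2|y|^{2-n}$. This is $\lesssim h|y|^{1/2-n}$ because $\eps R^{3/2}\lesssim1$. For $n=2$ we use that $L\Phi_p=0$ away from $p$, with \eqref{gamma} and \eqref{Psi}, to get $|e|\lesssim\eps^2|y|^{-2}+\eps\rho|y|^{-3}$.

On the core, $G$ is the Euclidean metric plus $\eps t\,\partial_zg_z|_{(p,0)}+O(\eps^2)$, and this first order term is invariant under $y\mapsto-y$. We have $\psi=\psi_1+O(\eps hd^{-\alpha})$, with an additional $O(\eps\rho)=o(hd)$ when $n=2$. The terms with $\cO^\pm$ and $Y$ are $O(h\theta)$ by \eqref{small}. Hence on the core
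\begin{equation}\label{coreE}
E=E_0+L_s\psi_1+o(hd),\qquad E_0=O(h)\text{ even in }y.
\end{equation}
Together with Lemma \ref{ends}(i), this shows that $\|\chi(|y|/2R)E\|_\cY\lesssim h$.

Next, $\int_{\Omega_s}Z\,dy\,dt=0$ by oddness, $|\psi|\lesssim h|y|$, and $|Z|\le|y|^{-n-3}$. So $|\cR'(0)|\lesssim h$.

Let $\tilde\cR=(\chi(|y|/2R)\cR,\cR')$, with values in $\cY\times\R^n$. We claim that
\begin{equation}\label{lip}
\|\partial_{(\phi,\lambda)}\tilde\cR\|\lesssim h+d^2+\|\phi\|+|\lambda|.
\end{equation}
On the ends, \eqref{LminusD} contributes $O(d^2)$ and $\cD^\pm$ contributes $O(h)$. The difference between the linearizations of $\cN$ at $\gamma+\phi$ and at $\Gamma$ contributes $O(h+\|\phi\|)$. On the core, the metric and the immersion differ from the Euclidean catenoid by $O(h+\|\phi\|)$ after a vertical translation. There the term with $Z$ contributes $O(h+\|\phi\|+|\lambda|)$, and the term with $Y$ contributes $O(\eps h(\eps/\eps_0)^2)$. Finally, the derivative of $\int_\Omega Z$ in $\phi$ is the integral over $M$ of $Z$ times the normal variation. It differs from the same expression on $K_s$ by $O(h+\|\phi\|)$. This proves \eqref{lip}.

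Since $h=o(R^{-1/2})$, Lemma \ref{catlin} and the contraction principle give the unique solution, and its norm is $\lesssim h$. The expressions estimated above depend smoothly on $s$, and a unit variation of $\xi$ obeys the bounds we used for $\xi$. So $\|\partial_\xi\tilde\cR\|\lesssim h$ at the solution. Differentiating \eqref{inner} gives the bound on the derivative.

To prove \eqref{force} we integrate \eqref{inner} against $J_a$, which defines a bounded functional on $\cY$. By Lemma \ref{catlin} and \eqref{lip},
\[
\lambda\cdot\int ZJ_a=\int\chi(|y|/2R)EJ_a+O\big((h+d^2)h\big).
\]
Insert \eqref{coreE} and Lemma \ref{ends}(ii). The even terms integrate to zero. The term $e$ and the error terms contribute $O(h^2d^{-\alpha}\log R)+o(hd)=o(hd)$. Removing the cutoff from $L_s\psi_1$ costs $O(hR^{2-2n})$. Lemma \ref{catforce} and $f^+-f^-=2u$ now give \eqref{force}.
\end{proof}

\section{The global equation and the reduced volume}\label{Sglobal}

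\subsection*{The outer problem}

From now on $(\phi_i,\lambda_i)$ is the solution of the inner problem at $p_i$. With $\chi=\chi(|y|/R)$ and $\varrho=\gamma+\phi_i$, define
\[
\sigma_i^\pm=\chi B^\pm(\varrho)-B^\pm(\chi\varrho).
\]
This vanishes unless $R/2\le|y|\le R$, and we regard it as a function on $\Sigma$. The \emph{outer problem} is
\begin{equation}\label{outer}
\cO^\pm=\sum_i\sigma_i^\pm\ \text{ on }\Sigma,\qquad\int_\Omega Y=0.
\end{equation}

A solution of \eqref{outer} solves \eqref{constrained}. Indeed, outside the annuli $\cO^\pm=0$. This is the required equation outside the balls, and by \eqref{inner} it gives the required equation where $|y|\le R/2$. On an annulus $Z=0$, so \eqref{inner} says that $B^\pm(\varrho)=0$. Then \eqref{outer} says that $\cO^\pm+B^\pm(\chi\varrho)=0$, which is the required equation there.

\begin{proposition}\label{outerprop}
For each $\bp\in\cU$, \eqref{outer} has a unique solution in $\cB$. It satisfies
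\[
\|u-u_\bp\|_2+\|w\|_2+|\beta|\lesssim\ell\theta.
\]
The resulting hypersurface $M_\bp$ is smooth. Locally in $\bp$ it is parametrized by a smooth family of $C^{2,\alpha}$ embeddings.
\end{proposition}

\begin{proof}
In this proof $O(\theta)$ denotes a quantity which is $\lesssim\theta$ on $\cB$, in $\|\cdot\|_0$ or in $\R^{n_0}$, together with its derivative in $\xi$. By \eqref{graph} and \eqref{small},
\[
\cO^\pm=\pm\eps h\big(Lf^\pm-\beta\cdot k+O(\theta)\big).
\]
On an annulus, Lemma \ref{ends}(i) shows that $\sigma_i^\pm+\eps^2[L,\chi]\varrho$ has size at most a constant times $R^{-n}(R^{2-2n}+h)$. By \eqref{gamma} and Proposition \ref{innerprop}, $\varrho$ differs from $\ell\Lambda m^{-1}s^{n-1}\Phi_{p_i}$ by at most a constant times $R^{2-n}(R^{2-2n}+hR^{1/2})$. Since $R^{-n}\sim\eps h$ by \eqref{scales}, and the annuli are disjoint,
\[
\sum_i\sigma_i^\pm=\eps h\big(\Lambda S(u)+O(\theta)\big).
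\]

Over a point outside the discs $\{|y|\le20\}$, the fiber of $\Omega$ is an interval $(z_-,z_+)\supset[-\eps_0,\eps_0]$. The volume density is $1+O(z^2)$, so the fiber integral of $Y$ is $k(z_++z_-+O(h^3))$. Here $z_++z_-=2hw$ outside the balls, and $z_++z_-=2hw+\eps\chi(\phi_i|_{E^+}-\phi_i|_{E^-})$ in the balls. The parts of $\Omega$ over the discs contribute $O(m\eps^nh)$. Thus $\int_\Omega Y=2h(\int_\Sigma kw+O(\theta))$.

Consequently \eqref{outer} has the form
\begin{equation}\label{outer2}
Lu-\Lambda S(u)=O(\theta),\qquad Lw-\beta\cdot k=O(\theta),\qquad\int_\Sigma kw=O(\theta).
\end{equation}
The operator $(w,\beta)\mapsto(Lw-\beta\cdot k,\int kw)$ has a uniformly bounded inverse in our norms. The first equation is
\[
P(u-u_\bp)=\Lambda\big(S(u)-S(u_\bp)-\partial_uS(u_\bp)(u-u_\bp)\big)+O(\theta).
\]
By Proposition \ref{LD}(iii), \eqref{outer2} becomes a fixed point problem on $\cB$. The map has derivative $\lesssim\ell(d/\ell+\theta)=o(1)$, and it moves the center by $\lesssim\ell\theta=o(d/\ell)$. This gives existence, uniqueness and the estimate. By uniqueness and equivariance, $M_\bp$ does not depend on the frames. It is smooth by elliptic regularity for \eqref{constrained}.

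Finally fix $m$ and $\bp$. For $\bp'$ near $\bp$ choose frames and diffeomorphisms of $\Sigma$, smooth in $\bp'$ and equal to the identity at $\bp'=\bp$. We require that they carry the $y$ coordinates about $p_i$ to the $y$ coordinates about $p_i'$ on $\{|y|\le3R\}$. Pull back $u$ and $w$ by these diffeomorphisms. Then \eqref{inner} and \eqref{outer} become equations between fixed Banach spaces, smooth in $\bp'$ and in the unknowns. Their linearizations in the unknowns are invertible by the contraction estimates. The implicit function theorem gives a smooth branch of solutions. Our solutions are interior to the balls in which they are unique, so this branch is $M_{\bp'}$.
\end{proof}

\subsection*{The reduced volume}

Define the smooth function
\[
\cW:\cU\to\R,\qquad\cW(\bp)=2|\Sigma|-|M_\bp|.
\]
We write $s_i=s(u(p_i))$, so that $s_i=u_\bp(p_i)+o(d)$.

Outside the cores, $M_\bp$ consists of two graphs $z=F$. In the unscaled metric they satisfy
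\begin{equation}\label{F}
|F|\lesssim h,\qquad|\nabla F|\lesssim h+|y|^{1-n},\qquad|\nabla^2F|\lesssim hd^{-\alpha}+\eps^{-1}|y|^{-n}.
\end{equation}
The terms containing $y$ occur only in the balls $B(p_i,\rho)$. So $\int|\nabla F|^2=o(1)$, and the cores have total volume $O(m\eps^n)=o(1)$. In particular $M_\bp\to2\Sigma$ as varifolds.

\begin{lemma}[Derivative of the volume]\label{gradient}
We have
\begin{equation}\label{grad}
\nabla_{p_i}\cW=-\frac{2\omega}n\,\eps^n\ell\,\big(\nabla(u_\bp^n)(p_i)+o(d)\big).
\end{equation}
If \eqref{J} holds and $\bp$ is a critical point of $\cW$, then $M_\bp$ is minimal.
\end{lemma}

\begin{proof}
Move $p_i$ with the $a$-th frame vector as velocity, transporting the frame in parallel. Let $\dot X$ be the velocity of $M_\bp$. Differentiating the constraints in \eqref{constrained} gives
\[
\int_MY\langle\dot X,\nu\rangle=0,\qquad\int_MZ_{p_j}\langle\dot X,\nu\rangle=0\ \ (j\ne i),\qquad\int_MZ_{p_i}\langle\dot X,\nu\rangle=-\int_\Omega\dot Z_{p_i}.
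\]
Hence the derivative of $\cW$ is $-\eps^{n+2}\lambda_i\cdot\int_\Omega\dot Z_{p_i}$. The normal coordinates of a fixed point change with velocity $-e_a+O(r^2)$. So $\dot Z_{p_i}=-\eps^{-n-4}(\partial_aZ+O(\eps^2|y|^{-n-2}))$. We replace $\Omega$ by the translate of $\Omega_s$, using $|\psi|+|\phi|\lesssim h|y|$, and apply the divergence theorem. This gives
\[
\partial_a\cW=\eps^{n-1}\lambda_i\cdot\Big(\int_{K_s}ZJ_a+O(h)\Big).
\]
Since $|\lambda_i|\lesssim h=o(d)$, \eqref{force} and Proposition \ref{outerprop} imply \eqref{grad}.

The matrix multiplying $\lambda_i$ is $-c_s\mathrm{Id}+O(h)$, which is invertible. So at a critical point every $\lambda_i$ vanishes and $H=h\,\beta\cdot Y$. Let $\mathcal V_b$ be a Killing field with normal part $k_b$. Then
\[
0=\int_MH\langle\mathcal V_b,\nu\rangle=h\sum_a\beta_a\int_MY_a\langle\mathcal V_b,\nu\rangle.
\]
On the two sheets $Y=\pm k$ and $\nu=\pm\partial_z+O(|\nabla F|)$. By \eqref{F} the last integral is $2\delta_{ab}+o(1)$. Hence $\beta=0$ and $H=0$.
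\end{proof}

\begin{lemma}[Volume]\label{volume}
We have $\cW(\bp)=(A_n+o(1))\,\eps^n\sum_is_i^n$. If $n=2$, the term $o(1)$ can be replaced by $o(d)$.
\end{lemma}

\begin{proof}
Let $R_1=\log m$ if $n\ge3$, and $R_1=m$ if $n=2$. Let $\Sigma'=\Sigma\setminus\bigcup B(p_i,\eps R_1)$. The volume element of a graph $z=F$ is
\[
1+\tfrac12(|\nabla F|^2-VF^2)+O(|F|^3+|F||\nabla F|^2+|\nabla F|^4).
\]
We integrate the quadratic term by parts over $\Sigma'$. By \eqref{graph} and \eqref{constrained},
\[
|LF|\lesssim|H|+F^2+|\nabla F|^2+(|F|+|\nabla F|^2)|\nabla^2F|,\qquad|H|\lesssim h\ell\theta+\ell|y|^{-n-3}.
\]
Inserting \eqref{F}, we find that each sheet over $\Sigma'$ has volume
\[
|\Sigma'|-\frac12\sum_i\oint_{\partial B(p_i,\eps R_1)}F\,\partial_rF+O\big(h^2\ell\theta+m\eps^n\ell(\theta+R_1^{2-2n})\big).
\]
The error is $o(m\eps^n)$, and it is $O(d^2m\eps^2)$ when $n=2$.

On $\{|y|\le R_1\}$ the metric $G$ and the immersion $X$ differ from the Euclidean metric and the translated catenoid by $O(hR_1)$. So we may compute the remaining volume, the volumes of the deleted balls, and the boundary integrals on the translated catenoid. The error is $O(\eps^nhR_1^{C})$ per bridge, with $C=C(n)$. The translation cancels between the two boundary integrals. By Lemma \ref{catvol} the $i$-th bridge then contributes $-\eps^ns_i^n(A_n+O(R_1^{2-2n}\log R_1))$ to $|M_\bp|-2|\Sigma|$. Summing over $i$ proves the lemma.
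\end{proof}

\section{Main results}\label{Smain}

\begin{theorem}\label{main}
Let $n\ge2$. Let $\Sigma^n$ be a closed, connected, embedded, two-sided minimal hypersurface of a Riemannian manifold $(N^{n+1},g)$, and assume \eqref{J}.

If $\Sigma$ is stable, some neighborhood of $\Sigma$ contains no minimal doubling of $\Sigma$.

If $\Sigma$ is unstable, then for every sufficiently large $m$ there is an embedded minimal doubling $M_m$ of $\Sigma$ with exactly $m$ holes. Moreover there are points $p_1,\dots,p_m\in\Sigma$ and a number $\eps_m>0$ such that the following hold as $m\to\infty$, with $\Lambda_*$ and $\mu_*$ as in Lemma \ref{obstacle}.
\begin{enumerate}[(i)]
\item $M_m$ is diffeomorphic to the double of $\Sigma$ with $m$ balls removed. It converges to $\Sigma$ in Hausdorff distance and to $2\Sigma$ as a varifold.
\item $\dist(p_i,p_j)\ge\delta m^{-1/n}$ for $i\ne j$, with $\delta>0$ independent of $m$, and $\frac1m\sum\delta_{p_i}\to\mu_*$ weakly.
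\item After dilation by $1/\eps_m$ about $p_i$, $M_m$ converges to the catenoid $K_1$, uniformly in $i$. We have
\[
\eps_m^{n-2}=(1+o(1))\frac{T\Lambda_*}{\omega m}\quad(n\ge3),\qquad\log\eps_m=-(1+o(1))\frac{2\pi m}{\Lambda_*}\quad(n=2).
\]
\item $|M_m|=2|\Sigma|-(A_n+o(1))\,m\eps_m^n<2|\Sigma|$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose first that $\Sigma$ is unstable. We minimize $\cW$ on the compact set
\[
\cK=\{\bp\in\Sigma^m:\dist(p_i,p_j)\ge\delta d\text{ for }i\ne j,\ D(\bp)\le\kappa\}\subset\cU,
\]
and show that a minimizer is an interior point.

\emph{Step 1: Comparison configurations.}
We claim that there are configurations in $\cK$ with $D\to0$ as $m\to\infty$. Partition $\Sigma$, up to a null set, into finitely many open sets $U_l$ of small diameter. In each choose a compact subset of at least half the volume. A maximal $\delta d$-separated set in that subset has at least $c\,\delta^{-n}m|U_l|$ points, where $c$ depends only on $\Sigma$. Since $\mu_*$ has bounded density, this exceeds $m\mu_*(U_l)+1$ when $m$ is large, provided $\delta$ is small independently of the partition. Select $m\mu_*(U_l)+O(1)$ of these points for each $l$, with total number $m$. Refining the partition slowly as $m\to\infty$ proves the claim.

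\emph{Step 2: The distribution of a minimizer.}
Consider any sequence $\bp\in\cK$ with $m\to\infty$. Along a subsequence $\mu_\bp$ converges weakly to a probability measure $\mu$, which has bounded density because the points are separated. The functions $u_\bp$ are bounded in $W^{2,q}$, so we may assume $(u_\bp,\Lambda_\bp)\to(u,\Lambda)$ in $C^1\times\R$. The limit satisfies the hypotheses of Lemma \ref{compare}. With $I$ as in that lemma, Lemma \ref{volume} and \eqref{scales} give
\[
m^{2/(n-2)}\cW\to A_n(TI/\omega)^{n/(n-2)}\quad(n\ge3),\qquad m^{-1}\log\cW\to-4\pi/I\quad(n=2).
\]
Both limits are strictly increasing in $I$. For the configurations of Step 1, $I=\Lambda_*$ by Proposition \ref{LD}(i). So every limit of minimizers has $I\le\Lambda_*$, and hence $\mu=\mu_*$ by Lemma \ref{compare}. From now on $\bp$ is a minimizer. We have shown that $D(\bp)\to0$ and $(u_\bp,\Lambda_\bp)\to(u_*,\Lambda_*)$.

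\emph{Step 3: A favorable position for one point.}
Fix $i$, and let $\bp'$ be $\bp$ with $p_i$ deleted. Then $Lu_{\bp'}=\frac1m\sum_{j\ne i}c_j\eta_{p_j}$, where $c_j=\Lambda_{\bp'}s(u_{\bp'}(p_j))^{n-1}$. By the bound on $\kappa_0$ in Proposition \ref{LD}, there are constants $c_0,C_0>0$ \emph{independent of $\delta$} with $c_j\ge c_0$ and $|Vu_{\bp'}|\le C_0-1$.

Choose a smooth radial $\eta^+\ge0$ supported in the unit ball of $\R^n$, with integral one. There is a smooth radial function $v_0$ supported in that ball with $\Delta v_0=\eta^+-\eta$. With $x_j$ the normal coordinates at $p_j$, put
\[
U=u_{\bp'}+\frac1m\sum_{j\ne i}c_j\rho^{2-n}v_0(x_j/\rho).
\]
Then $U=u_{\bp'}+O(d^2)$, with $U=u_{\bp'}$ outside the balls $B(p_j,\rho)$. By \eqref{eta}, for each $j\ne i$ and large $m$,
\[
\Delta U\ge\frac{c_0}m\rho^{-n}\eta^+(x_j/\rho)-C_0.
\]

Let $p^*$ be a maximum point of $U-d\dist(\cdot,p_i)$ on $\Sigma$. We claim that
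\begin{equation}\label{sep}
\dist(p^*,p_j)\ge2\delta d\qquad\text{for all }j\ne i.
\end{equation}
Suppose this fails for some $j$. Let $\Phi^+(r)$ be a smooth radial function whose Euclidean Laplacian is $\rho^{-n}\eta^+(\cdot/\rho)$. It is nondecreasing, and its derivative is $r^{1-n}/\omega$ for $r\ge\rho$. For large $m$ the function
\[
U-\frac{c_0}m\Phi^+(|x_j|)+C_0|x_j|^2
\]
is subharmonic on $B(p_j,d)$, since the curvature terms are $O(d^2)$. So there is $q\in\partial B(p_j,d)$ with
\[
U(q)-U(p^*)\ge\frac{c_0}m\big(\Phi^+(d)-\Phi^+(2\delta d)\big)-C_0d^2\ge\Big(\frac{c_0}\omega\log\frac1{2\delta}-C_0\Big)d^2.
\]
We now make the final choice of $\delta$, so that the right side is at least $3d^2$. Since $\dist(q,p^*)\le2d$, this contradicts the choice of $p^*$. Thus \eqref{sep} holds.

\emph{Step 4: Moving the point.}
We show that $p^*=p_i$. Suppose not, and let $l=\dist(p^*,p_i)>0$. Then $U(p^*)\ge U(p_i)+d\,l$. Take a minimizing geodesic from $p_i$ to $p^*$. The balls $B(p_j,\delta d/3)$, $j\ne i$, are disjoint and convex and contain neither endpoint. Replace the part of the geodesic inside each of them by a shortest arc on its boundary. We obtain a path of length at most $2l$.

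For $p$ on this path, $(\bp',p)\in\cU$, because moving one point changes $D$ by at most $2/m$. The final configuration belongs to $\cK$ by \eqref{sep}. Along the path $U=u_{\bp'}$, so Lemmas \ref{add} and \ref{gradient} give
\[
\nabla_p\cW=-\frac{2\omega}n\,\eps^n\ell\,\big(\nabla(U^n)(p)+o(d)\big).
\]
Here $\eps$ and $\ell$ vary along the path. If $n\ge3$, Lemma \ref{add} shows that $\eps^n\ell$ is constant up to a factor $1+o(d)$. If $n=2$, Lemma \ref{volume} gives
\[
\frac{\eps^2\ell}{\cW}=(1+o(d))\frac{\ell}{\pi\sum_js_j^2},
\]
and by Lemma \ref{add} this is constant up to a factor $1+o(d)$. Put $\tilde\cW=\cW$ if $n\ge3$ and $\tilde\cW=\log\cW$ if $n=2$. Since $|\nabla U|\lesssim1$ on the path, there is a number $c>0$ such that $\nabla_p\tilde\cW=-c(\nabla(U^n)(p)+o(d))$ along the whole path. Integrating,
\[
\tilde\cW(\bp',p^*)-\tilde\cW(\bp)=-c\big(U(p^*)^n-U(p_i)^n+o(d)\,l\big)<0,
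\]
because $U$ has a uniform positive lower bound. This contradicts the minimality of $\cW(\bp)$.

\emph{Step 5: Conclusion.}
By Step 4 and \eqref{sep}, the points of $\bp$ are $2\delta d$-separated. By Step 2, $D(\bp)<\kappa$. So $\bp$ is interior to $\cK$, and $M_m=M_\bp$ is minimal by Lemma \ref{gradient}. Statements (i) and (ii) follow from the construction, \eqref{F} and Step 2.

Since $p^*=p_i$, we have $U(p_i)\ge\max U-O(d)$. As $U\to u_*$ uniformly and $\max u_*=1$, we get $s_i\to1$ uniformly in $i$. With $\eps_m=\eps$, statement (iii) follows from Proposition \ref{innerprop} and \eqref{scales}. Statement (iv) follows from Lemma \ref{volume}.

\emph{The stable case.}
Let $v>0$ be a first eigenfunction of $L$. If $Lv<0$, the graphs $z=\tau v$ foliate a neighborhood of $\Sigma$, and their mean curvature vectors point towards $\Sigma$ for $\tau\ne0$. By the maximum principle, $\Sigma$ is the only closed minimal hypersurface in that neighborhood. If $Lv=0$, then by \eqref{J} the flow of a Killing field moves $\Sigma$ through a foliation of a neighborhood by minimal graphs. By the strong maximum principle, every connected closed minimal hypersurface in that neighborhood is a leaf. In neither case is there a doubling.
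\end{proof}

\section{Doubling in spheres, shrinkers and generic manifolds}\label{Sapp}

\subsection*{Round spheres and the spherical shrinker}

\begin{theorem}\label{spheres}
Let $n\ge2$. For every sufficiently large $m$ the following hold.
\begin{enumerate}[(i)]
\item The round $\Sph^{n+1}$ contains an embedded minimal hypersurface diffeomorphic to $\#_{m-1}\Sph^1\times\Sph^{n-1}$ which doubles the equator. Its volume is less than $2|\Sph^n|$, and only finitely many isometries of $\Sph^{n+1}$ preserve it.
\item For $1\le j\le n-1$, $\Sph^{n+1}$ contains an embedded minimal hypersurface diffeomorphic to
\[
(\Sph^j\times\Sph^{n-j})\,\#\,(\Sph^j\times\Sph^{n-j})\,\#\,\big(\#_{m-1}\Sph^1\times\Sph^{n-1}\big).
\]
\item $\R^{n+1}$ contains a closed embedded self-shrinker of mean curvature flow diffeomorphic to $\#_{m-1}\Sph^1\times\Sph^{n-1}$ which doubles the spherical shrinker.
\end{enumerate}
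\end{theorem}

\begin{proof}
On the equator $L=\Delta+n$, and its kernel consists of the linear functions. On the minimal product $\Sph^j(\sqrt{j/n})\times\Sph^{n-j}(\sqrt{(n-j)/n})$ we have $L=\Delta+2n$. Its kernel is spanned by the products of a linear function on each factor. In both cases these fields come from rotations.

Self-shrinkers are the minimal hypersurfaces of the metric $e^{-|x|^2/2n}g_{\mathrm{Euc}}$. The Jacobi operator of the sphere of radius $\sqrt{2n}$ is a positive multiple of $\Delta_{\Sph^n(1)}+2n$. It has no kernel, since $n<2n<2(n+1)$. In all three cases $V>0$, so Theorem \ref{main} applies.

It remains to prove finiteness in (i). Let $\mathcal G$ be the identity component of the compact group of isometries preserving $M_m$. Choose $c>0$ small. By \eqref{F} and Theorem \ref{main}(iii), the invariant set $\{|A|\ge c/\eps_m\}\subset M_m$ lies in the union of the disjoint balls of radius $C\eps_m$ about the $p_i$, and it meets each of these balls. By connectedness, every element of $\mathcal G$ moves every $p_i$ by at most $2C\eps_m$. The $p_i$ become equidistributed in the equator. So every element of $\mathcal G$ is $o(1)$-close to the identity on the hyperplane spanned by the equator, and by connectedness on all of $\R^{n+2}$. A small neighborhood of the identity in $O(n+2)$ contains no nontrivial subgroup, so $\mathcal G$ is trivial.
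\end{proof}

\subsection*{Generic metrics}

\begin{corollary}
Let $(N^{n+1},g)$ be closed, with $3\le n+1\le7$ and $g$ bumpy. Then $N$ contains connected closed embedded minimal hypersurfaces of uniformly bounded volume and arbitrarily large first Betti number.
\end{corollary}

\begin{proof}
By \cite{Zhou,MN}, such a manifold contains a closed embedded two-sided minimal hypersurface of index one. Its unstable component is nondegenerate, so Theorem \ref{main} applies to it. The doubling $M_m$ has $b_1\ge m-1$.
\end{proof}

\subsection*{The hypothesis on Jacobi fields}

\begin{proposition}\label{counter}
For every $n\ge2$ there are metrics on $\Sph^{n+1}$, arbitrarily $C^\infty$-close to the round one, with the following properties. The equator $\Sigma$ is totally geodesic and unstable, but no sequence of minimal doublings converges to $2\Sigma$ as varifolds and to $\Sigma$ in Hausdorff distance.
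\end{proposition}

\begin{proof}
Write the equator as $\{x_{n+2}=0\}$, and let $\mathcal V=x_1\partial_{n+2}-x_{n+2}\partial_1$. Put
\[
\varphi=\tilde\chi\,x_1x_{n+2}^3,\qquad\tilde\chi=1-\chi\big(2(x_1^2+x_{n+2}^2)\big),\qquad g=e^{2\tau\varphi}g_{\mathrm{round}},
\]
with $\tau>0$ small. Since $\varphi$ vanishes to third order on $\Sigma$, the equator remains totally geodesic and has the same Jacobi operator. On $\{|x_{n+2}|<\frac1{10}\}$ we have
\[
\mathcal V\varphi=\tilde\chi\,x_{n+2}^2(3x_1^2-x_{n+2}^2)\ge0,
\]
with strict inequality on $\{\tilde\chi>0\}\setminus\Sigma$.

The Lie derivative of $g$ along $\mathcal V$ is $2\tau(\mathcal V\varphi)g$. So a closed minimal hypersurface $M$ in this neighborhood satisfies $\int_M\mathcal V\varphi=0$, and hence $M\cap\{\tilde\chi>0\}\subset\Sigma$. If $M$ is connected and close to $2\Sigma$ as a varifold, this intersection is nonempty. Unique continuation then gives $M=\Sigma$, which is not a doubling.
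\end{proof}

\end{document}
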